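\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\con}{\leadsto}
\newcommand{\ncon}{\not\leadsto}

\begin{document}

\title{\Large The IIIC and Widom's Scaling Law for 3D Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\footnotesize
{\bf Abstract:}
We determine when bond percolation on $\ZZ^3$ has an {\it inhomogeneous incipient infinite cluster}. If the density at distance $r$ from the origin is $p_c+r^{-\lambda}$, there is an infinite cluster for $\lambda<1/\nu$ and none for $\lambda>1/\nu$, where $\nu$ is the upper exponent of the supercritical correlation length $\xi$. The cluster is unique, its volume obeys a strong law, and its scale dimension is $3-\beta\lambda$ whenever the exponent $\beta$ exists. The precise borderline is $\xi\asymp r/\sqrt{\log\log r}$. These results come from showing that the uniform model can be coarse grained at a fixed multiple of $\xi$, all the way down to $p_c$. In the same way we prove Widom's scaling law: the surface tension and the maximal flow per unit area are both of order $\xi^{-2}$. We also show that slabs start to percolate at a thickness of order $\xi$.
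}
\end{quote}

\section{Introduction}

Chayes, Chayes and Durrett \cite{CCD} proposed to build an incipient infinite cluster by letting the density of a percolation model depend on the distance $r$ to the origin, for instance as
\begin{equation}
\label{power}
p(r)=p_c+\frac1{r^\lambda}.
\end{equation}
They showed that in the plane an infinite cluster survives up to $\lambda_c=1/\nu$, where $\nu$ is the exponent of the correlation length $\xi$. Chayes and Nolin \cite{CN} later proved that this {\it inhomogeneous incipient infinite cluster} (IIIC) has dimension $2-\beta\lambda$, and they located the borderline at $\xi(p(r))\asymp r/\log\log r$. Their proofs rest on a principle due to Kesten \cite{Ke}: a connection which reaches the correlation length continues to infinity at a bounded cost. They expected this principle to hold in all low dimensions, but the arguments of \cite{CCD} and \cite{CN} use planar circuits throughout.

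Two recent works have opened up the critical point of $\ZZ^3$. Feng \cite{F}, continuing the line of Kozma and Nitzan \cite{KN}, found an inequality which compares a cluster with a fixed path, and deduced that the one--arm probability decays polynomially. Guo, Li and Zeng \cite{GLZ} then proved quasi--multiplicativity and hyperscaling at $p=p_c$. The inhomogeneous problem, however, takes place above $p_c$. There the standard coarse graining \cite{GM}, \cite{P} begins at a length which has not been matched with $\xi$; see \cite{DKT} for quantitative bounds and \cite{BCKS} for a theory based on scaling postulates.

We show that on $\ZZ^3$ the coarse graining can begin at a constant multiple of $\xi$. For the uniform model, the main consequence is the law predicted by Widom \cite{W} for the surface tension,
\begin{equation}
\label{widom}
\sigma(p)\asymp \xi(p)^{-2}.
\end{equation}
Here $\sigma$ is the coefficient of the area law of Aizenman, Chayes, Chayes, Fr\"ohlich and Russo \cite{ACCFR}. The same law holds for the maximal flow, whose critical exponent was bounded in \cite{CC}. For the model of Eq.(\ref{power}), we obtain $\lambda_c=1/\nu$ and, for every $\lambda<\lambda_c$, the dimension
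\begin{equation}
\label{dim}
D_H=3-\beta\lambda .
\end{equation}
The borderline differs from the planar one, because the obstacles are now surfaces and their cost is given by Eq.(\ref{widom}). It is found at
\begin{equation}
\xi(p(r))\asymp\frac{r}{\sqrt{\log\log r}} .
\end{equation}
Only Eq.(\ref{dim}) presupposes the existence of an exponent, and it follows from a strong law which does not. As in \cite{CN}, the correlation length is always the supercritical one.

\section{Setup and Statement of Theorems}

\subsection{Setting}

The bonds of $\ZZ^3$ are independently {\it occupied} or {\it vacant}. We write $\PP_p$ for the measure with uniform density $p$ and $P_\infty(p)$ for the percolation probability. The FKG and BK inequalities and other standard facts are in \cite{Gr}.

Let $\|z\|$ be the supremum norm. The box $S_n(z)$, its boundary $\partial S_n(z)$ and the annulus $A_z(m,n)$ consist of the sites whose distance to $z$ is, respectively, at most $n$, equal to $n$, and in $[m,n]$. The center is omitted when it is the origin, and radii are rounded down. A path {\it crosses} $A_z(m,n)$ if it meets both $S_m(z)$ and $\partial S_n(z)$. It then has a subpath which does so inside the annulus.

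The event that an occupied path joins the sets $X$ and $Y$ is written $X\con Y$. A path is not assumed to be occupied unless we say so: for a fixed path $\gamma$, the event $\gamma\con Y$ means that some site of $\gamma$ is connected to $Y$. We set
$$
\pi_p(n)=\PP_p(0\con\partial S_n),\qquad \pi=\pi_{p_c},\qquad \pi(m|n)=\PP_{p_c}(S_m\con\partial S_n).
$$
The letters $c$ and $C$ denote positive constants which may change from line to line. Unless otherwise stated they depend on nothing, and in particular not on $p$. We write $f\asymp g$ for $cg\le f\le Cg$.

We use two results from recent preprints, exactly as stated here. The first is Theorem 1.1 of \cite{GLZ}, whose proof calls on an annulus estimate from a forthcoming companion paper by the same authors. It provides $0<a'\le a<1$ and an integer $K_0$ such that, for $1\le m\le n$ and $x\ne0$,
\begin{gather}
\label{qm}
c\Big(\frac mn\Big)^{a}\le\frac{\pi(n)}{\pi(m)}\asymp\pi(m|n)\le C\Big(\frac mn\Big)^{a'},\\
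\label{two}
\PP_{p_c}\big(0\con x\text{ in }S_{K_0\|x\|}\big)\ge c\,\pi(\|x\|)^2 .
\end{gather}
The second is Theorem 2 of \cite{F}. Consider independent bond percolation on any finite graph, with arbitrary densities in $[0,1]$. For disjoint sets of sites $X,X'$ and any set $T$,
\begin{equation}
\label{feng}
\PP(X\con X',\ X\ncon T)\le\PP(X\con X')\,\max_\gamma\PP(\gamma\ncon T)^{1/3},
\end{equation}
where $\gamma$ runs over the self--avoiding paths from $X$ to $X'$. In \cite{F} the set $X$ is a single site. The general case follows by collapsing $X$ to a point, which can only decrease $\PP(\gamma\ncon T)$.

\subsection{Correlation Lengths}

Our interest is in the vicinity of $p_c$, and since $p_c<\frac12$ we state the results for $p\le\frac12$. For $p>p_c$ the correlation length is defined by
\begin{equation}
\frac1{\xi(p)}=-\lim_{n\to\infty}\frac1n\log\PP_p(0\con\partial S_n,\ 0\ncon\infty).
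\end{equation}
The limit exists and is also the decay rate of the truncated two--point function along an axis \cite{CCGKS}. We put $\xi(p_c)=\infty$ and
\begin{equation}
\nu=\limsup_{p\downarrow p_c}\frac{\log\xi(p)}{|\log(p-p_c)|}.
\end{equation}
The proofs are carried out with the finite--size length
\begin{equation}
\label{L}
L(p)=R\,m(p),\qquad m(p)=\min\{m\ge1:\ \PP_p(S_m\ncon\partial S_{Rm})\le\delta\},
\end{equation}
where $R$ and $\delta$ are constants fixed in Section 3. This length is nonincreasing in $p$, and it is finite for $p>p_c$. The appendix shows that
\begin{equation}
\label{equiv}
\xi(p)\asymp L(p)\qquad\text{and}\qquad 0<\nu<\infty .
\end{equation}

Three further quantities measure how far the system is from criticality. First, let $\Gamma_N$ be the boundary of the square $[\frac12,N+\frac12]^2\times\{\frac12\}$, and let $W_N$ be the event that no occupied circuit has odd linking number with $\Gamma_N$. Equivalently, $\Gamma_N$ bounds (mod 2) a surface of plaquettes dual to vacant bonds. The {\it surface tension} is $\sigma(p)=-\lim N^{-2}\log\PP_p(W_N)$; see \cite{ACCFR}. Second, let $F_N$ be the maximal number of bond--disjoint occupied paths joining the bottom to the top within $[0,N]^3$. The {\it flow constant} is $\varphi(p)=\lim N^{-2}\EE_p(F_N)$; see \cite{Z}. Third, let $\ell(p)$ be the least $k$ for which the slab $\ZZ^2\times\{1,\dots,k\}$ percolates at density $p$.

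\begin{theorem}
\label{uniform}
The following hold uniformly in $p\in(p_c,\frac12]$.
\begin{enumerate}[(i)]
\item For all $N\ge1$,
$$-\log\PP_p(W_N)\asymp N+\frac{N^2}{\xi(p)^2}.$$
This remains true at $p=p_c$, where it is a perimeter law.
\item For $N\ge C\xi(p)$, we have $\EE_p(F_N)\asymp N^2/\xi(p)^2$.
\item We have $\ell(p)\asymp\xi(p)$.
\end{enumerate}
In particular, $\sigma(p)\asymp\varphi(p)\asymp\xi(p)^{-2}$.
\end{theorem}

\subsection{Description of the Model}

A {\it profile} is a nonincreasing function $p:[0,\infty)\to(p_c,\frac12]$. Under the associated measure $\tilde\PP$, with expectation $\tilde\EE$, the bond $\{x,y\}$ is occupied with probability $p(\max\{\|x\|,\|y\|\})$. Let $\Psi_N$ count the sites of $S_N$ which are connected to infinity. As in \cite{CN}, we compare it with
\begin{equation}
I_N=\sum_{z\in S_N}P_\infty\big(p(\|z\|)\big).
\end{equation}

\begin{theorem}
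\label{main}
Suppose that $\xi(p(r))=O(r^w)$ for some $w\in(0,1)$.
\begin{enumerate}[(i)]
\item There is $\tilde\PP$--a.s.~exactly one infinite cluster.
\item With constants depending on the profile,
\begin{equation}
\label{L1}
\tilde\EE\Big|\frac{\Psi_N}{I_N}-1\Big|\le CN^{-c},
\end{equation}
and $\Psi_N/I_N\to1$ almost surely.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{cor}
Let $p(r)=\min\{\frac12,\,p_c+r^{-\lambda}\}$ with $\lambda>0$. There is a.s.~an infinite cluster if $\lambda<1/\nu$, and a.s.~none if $\lambda>1/\nu$. In the first case, if $P_\infty(p)=(p-p_c)^{\beta+o(1)}$, then a.s.
\begin{equation}
\Psi_N=N^{3-\beta\lambda+o(1)} .
\end{equation}
\end{corollary}

The result on the borderline is an integral test which applies to every profile. It is stated and proved in Section 4.

\section{Proofs}

In the plane, two crossings of an annulus are tied together by a circuit. The first lemma takes the place of that construction. We say that a pair of sets is {\it separated} by $A_z(m,n)$ if one of them lies in $S_m(z)$ and the other lies outside $S_{n-1}(z)$.

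\begin{lemma}
\label{glue}
There are constants $b,C_1>0$ with the following property. Let $1\le m<n$ and $\epsilon=C_1(m/n)^b$. Consider independent percolation in a finite set $U\supset A_z(m,n)$, with densities at least $p_c$ in the annulus and arbitrary elsewhere. Let $\gamma,\gamma'$ be paths crossing the annulus, and let $(X,X')$ and $(T,T')$ be pairs separated by it. Then
\begin{enumerate}[(i)]
\item $\PP(\gamma\ncon\gamma')\le\epsilon$;
\item $\PP(T\con T',\ T\ncon\gamma)\le\epsilon\,\PP(T\con T')$;
\item $\PP(X\con X',\ X\ncon T)\le\PP(X\con X')\,\big[\PP(T\ncon T')+\epsilon\big]^{1/3}$.
\end{enumerate}
\end{lemma}

\begin{remark}
This lemma puts the tools of \cite{F} and \cite{GLZ} in a convenient form; the second moment computation along a path comes from those papers. Part (iii) treats $X$ and $T$ as wired sets, so it does not tell us whether two given clusters coincide. That question is settled by Lemma \ref{count} and Proposition \ref{fsc}, which are the main new steps.
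\end{remark}

\begin{proof}
Take $z=0$. For (i), it suffices to find a connection inside the annulus at density $p_c$. Suppose that both paths cross $A(k,6k)$. For $0\le i,j<k$ choose $x_i\in\gamma$ and $y_j\in\gamma'$ with $\|x_i\|=k+i$ and $\|y_j\|=6k-j$. Put $K_1=8K_0+2$, and let $Z$ count the pairs $(i,j)$ such that $x_i\con y_j$ in $S_{K_1k}$. By Eqs.(\ref{qm}) and (\ref{two}), $\EE Z\ge ck^2\pi(k)^2$.

Let $E_x=\{x\con\partial S_k(x)\}$ and $s=\|x-x'\|$. If $1\le s\le k/2$, the event $E_x\cap E_{x'}$ entails arms of length $s/3$ from $x$ and from $x'$, and a crossing of $A_x(2s,k)$. These are independent, so
$$
\PP_{p_c}(E_x\cap E_{x'})\le\pi(s/3)^2\,\pi(2s|k)\le C\pi(s)\pi(k)\le C\pi(k)^2\Big(\frac k{1+s}\Big)^a .
$$
The final bound is also valid for $s=0$, and for $s>k/2$ the probability is at most $\pi(k/6)^2\le C\pi(k)^2$. Since $\|x_i-x_{i'}\|\ge|i-i'|$ and $a<1$, the variable $Z_1=\sum_i\mathbb I_{E_{x_i}}$ has second moment at most $Ck^2\pi(k)^2$. So does $Z_2=\sum_j\mathbb I_{E_{y_j}}$. These two variables are independent and $Z\le Z_1Z_2$, whence $\PP_{p_c}(Z>0)\ge c_1>0$.

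By Eq.(\ref{qm}) there is an integer $K_2$ with $\pi(k'|K_2k')\le c_1/2$ for all $k'$. Taking $k=K_2k'$, we see that two paths crossing $A(k',K_1K_2k')$ are connected {\it within} this annulus with probability at least $c_1/2$. There are at least $c\log(n/m)-C$ disjoint annuli of this shape in $A(m,n)$, and (i) follows.

Every path from $T$ to $T'$ crosses the annulus. Hence (i) and Eq.(\ref{feng}), with target $\gamma$, give (ii) after an adjustment of $b$ and $C_1$. In particular
\begin{equation}
\label{hit}
\PP(\gamma\ncon T)\le\PP(T\ncon T')+\epsilon .
\end{equation}
This applies to every path from $X$ to $X'$, so Eq.(\ref{feng}) gives (iii).
\end{proof}

Fix an integer $M\ge2$ with $C_1M^{-b}\le\frac12$. Let $p\ge p_c$ and $M\le m\le n$. By part (ii), any path from $0$ to $\partial S_m$ is connected to $\partial S_n$ with probability at least $q=\frac12\pi(m/M|n)$. Then Eq.(\ref{feng}) gives $\pi_p(m)-\pi_p(n)\le(1-q)^{1/3}\pi_p(m)$, and therefore
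\begin{equation}
\label{reg}
\pi_p(n)\ge c\Big(\frac{1+m}{n}\Big)^a\pi_p(m).
\end{equation}
For $0\le m<M$ this follows directly from $\pi_p(n)\ge\pi(n)$. Since $2a<3$, summation yields
\begin{equation}
\label{sum}
\sum_{y\in S_{3k}}\pi_p(\|y\|/6)^2\le Ck^3\pi_p(k)^2\qquad(p\ge p_c,\ k\ge1).
\end{equation}

Next we pass from a single fixed path to all the occupied crossings at once. A union bound over starting points would lose a power of $n$. We avoid this loss by giving each site a weight inverse to the volume of its cluster.

\begin{lemma}
\label{count}
Consider independent percolation in a finite set $U\supset S_{4n}$, with a constant density $p\ge p_c$ in $S_{4n}$ and arbitrary densities elsewhere. Let $T\subset U$, and suppose that $\PP(\gamma\ncon T)\le\eta$ for every path $\gamma\subset S_{3n}$ of diameter at least $n$. Then
$$
\PP\big(\text{some occupied crossing of $A(n,3n)$ is not connected to $T$}\big)\le C\eta^{1/6}.
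$$
\end{lemma}

\begin{proof}
For $h>0$, attach a new leaf to each site of $S_{3n}$ by a bond of density $1-e^{-h}$, and let $\mathcal G$ be the set of leaves. Put $v(r)=r^3\pi_p(r)$ and $s=(hv(n))^{1/3}$. We first claim that if $\gamma$ crosses $A(n,2n)$ or $A(2n,3n)$, then
\begin{equation}
\label{ghost}
\PP(\gamma\ncon\mathcal G)\le Ce^{-cs}.
\end{equation}
An estimate of this kind is used at $p_c$ in \cite{GLZ}.

Let $M\le r\le n/10$ and $z\in\gamma$, with $S_r(z)\subset S_{3n}$. Let $V$ count the sites of $S_{r/M}(z)$ which are connected in $S_r(z)$ both to $\gamma$ and to $\partial S_r(z)$. By Lemma \ref{glue}(ii), each site is counted with probability at least $\frac12\pi_p(2r)$. Thus $\EE V\ge cv(r)$, by Eq.(\ref{reg}). Two counted sites $y,y'$ have arms of length $\|y-y'\|/6$, so Eq.(\ref{sum}) gives $\EE V^2\le Cv(r)^2$. Consequently $\PP(V\ge cv(r))\ge c$, and
$$
\PP\big(\gamma\con\mathcal G\text{ using only $S_r(z)$ and its leaves}\big)\ge c\min\{1,hv(r)\}.
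$$
To prove Eq.(\ref{ghost}) we may assume $s\ge10$. Take $r=\lfloor n/s\rfloor$. If $r\ge M$, then $hv(r)\ge hr^3\pi_p(n)\ge\frac18$, and there are $cs$ disjoint boxes $S_r(z)\subset S_{3n}$ centered on $\gamma$. The claim follows by independence. If $r<M$, then $h\ge M^{-3}$. As $\gamma$ has at least $n$ sites in $S_{3n}$, the probability is at most $e^{-hn}$, and $hn=h^{2/3}(hn^3)^{1/3}\ge M^{-2}s$. This proves the claim.

Call a cluster {\it stray} if it meets $S_n$ and $\partial S_{3n}$ but not $T$. For $x\in S_{3n}$, let $\mathcal C_x$ be its cluster. Put $Y_x=\partial S_{3n}$ if $\|x\|\le2n$, and $Y_x=S_n$ otherwise. Then $\PP(x\con Y_x)\le\pi_p(n)$, and every path from $x$ to $Y_x$ crosses $A(2n,3n)$ or $A(n,2n)$. By Eqs.(\ref{feng}) and (\ref{ghost}),
\begin{align*}
\EE\big[e^{-h|\mathcal C_x\cap S_{3n}|};\ \mathcal C_x\text{ stray}\big]
&\le\PP(x\con Y_x,\ x\ncon T\cup\mathcal G)\\
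&\le\pi_p(n)\min\{\eta,Ce^{-cs}\}^{1/3}\\
&\le C\pi_p(n)\,\eta^{1/6}e^{-c(hv(n))^{1/3}} .
\end{align*}
Integrate over $h\in(0,\infty)$ and sum over $x\in S_{3n}$. The left side becomes the expected number of stray clusters. The right side becomes at most $Cn^3\pi_p(n)\eta^{1/6}/v(n)=C\eta^{1/6}$.
\end{proof}

For even $n$, let $G_n$ be the event that $S_{n/2}\con\partial S_{4n}$ and that all the occupied paths in $S_{3n}$ which cross $A(n,3n)$ belong to a single cluster of $S_{20n}$. The next result says that as soon as crossings are likely to exist, they are likely to be unique.

\begin{proposition}
\label{fsc}
Let $\varepsilon>0$. For every sufficiently large multiple $R$ of $4$ there is a $\delta>0$ such that, for all $p\ge p_c$ and $m\ge1$,
\begin{equation}
\label{hyp}
\PP_p(S_m\ncon\partial S_{Rm})\le\delta
\end{equation}
implies $\PP_p(G_{Rm})\ge1-\varepsilon$.
\end{proposition}

\begin{proof}
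Put $n=Rm$ and $B(z)=S_m(z)$. We write $o(1)$ for a quantity which tends to zero, uniformly in all other parameters, when first $\delta\to0$ and then $R\to\infty$.

We begin by steering connections to a prescribed place, using symmetry in the manner of \cite{GM} and \cite{KN}. Let $N\in[n/2,n]$ be an integer, and cover $\partial S_N$ by $CR^2$ boxes $B(u)$ with $u\in\partial S_N$. By FKG, one of them satisfies
$$
\PP_p\big(B(0)\ncon B(u)\text{ in }S_N\big)\le\delta^{1/(CR^2)}=o(1).
$$
Given a lattice unit vector $e$, we may arrange by symmetry that $u\cdot e=N$. Reflection in the plane $\{x\cdot e=N\}$ gives the same bound for $B(u)$ and $B(2Ne)$ in $S_N(2Ne)$. Thus we can move along an axis by any even length in $[n,2n]$, in two hops which each fail with probability $o(1)$.

Let $D\le16$, and let $x,y\in S_{Dn}$ with $\|x-y\|\ge3n$. Round the coordinates of $y-x$ toward zero to even integers. Starting from $x$, we use these moves to correct the coordinate with the largest difference. We then correct each of the other two by overshooting by $n$ and coming back. This produces a bounded number of hops $x=z_0,z_1,\dots,z_J$ in $S_{(D+2)n}$, with $\|z_J-y\|\le1$. For $0<j<J$, the site $z_j$ is at distance at least $n/2$ from both $x$ and $z_{j+1}$. Apply Lemma \ref{glue}(iii) in $U=S_{(D+3)n}$ to the annulus $A_{z_j}(m,n/4)$, with $X=B(x)$, $T=B(z_{j+1})$ and $X'=T'=B(z_j)$. We get
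$$
\PP_p\big(B(x)\ncon B(z_{j+1})\text{ in }U\big)\le\PP_p\big(B(x)\ncon B(z_j)\text{ in }U\big)+o(1).
$$
Hence $B(x)\con S_{2m}(y)$ in $U$ with probability $1-o(1)$. Taking $x=0$ and $\|y\|=6n$ gives the first requirement of $G_n$. Moreover, a path $\gamma\subset S_{Dn}$ through $x$ of diameter at least $n$ crosses $A_x(m,n/4)$. For such a path, Eq.(\ref{hit}) gives
\begin{equation}
\label{steer}
\PP_p\big(\gamma\ncon S_{2m}(y)\text{ in }S_{(D+3)n}\big)=o(1).
\end{equation}

For uniqueness we need a target which is connected in the configuration itself, and we obtain one by exposing a distant box. From now on $U=S_{20n}$. Set
$$
y=(6n,0,0),\qquad Y=S_{2m}(y),\qquad z=(13n,0,0),\qquad Q=S_{3n}(z).
$$
Let $T$ be the first occupied self--avoiding path in $Q$ crossing $A_z(n,3n)$, in some fixed order. If there is none, which has probability $o(1)$, let $T=\varnothing$. By Eq.(\ref{steer}) with $D=16$, Lemma \ref{count} applies around $z$ with target $Y$ and $\eta=o(1)$. Therefore $\PP_p(T\ncon Y)=o(1)$.

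Let $\PP'$ be the conditional law given the bonds of $Q$. It is a product measure under which $T$ is deterministic, and the variable $\zeta=\PP'(T\ncon Y)$ has mean $o(1)$. Let $\gamma\subset S_{3n}$ have diameter at least $n$. Since $Q$ is disjoint from $S_{9n}$, Eq.(\ref{steer}) with $D=6$ shows that $\PP'(\gamma\ncon Y)=o(1)$. Lemma \ref{glue}(iii) for the annulus $A_y(2m,n)$, with $X=\gamma$ and $X'=T'=Y$, now gives
$$
\PP'(\gamma\ncon T)\le\eta':=o(1)+(\zeta+o(1))^{1/3}.
$$
We apply Lemma \ref{count} a second time, under $\PP'$, and average over the bonds of $Q$. Outside an event of probability $C\EE_p[(\eta')^{1/6}]=o(1)$, all occupied crossings of $A(n,3n)$ are connected to $T$ in $U$. As $T$ is an occupied path, they are connected to each other.
\end{proof}

We can now coarse grain. A site $z$ of the {\it block lattice} $\frac n2\ZZ^3$ is {\it good} if the translate of $G_n$ to $z$ occurs, and {\it bad} otherwise. The {\it core} of a good site is the distinguished cluster of $S_{20n}(z)$. Every occupied crossing of $A_z(n,3n)$ meets it. The core contains a path from $S_{n/2}(z)$ to $\partial S_{4n}(z)$, which crosses $A_{z'}(n,3n)$ for each neighbor $z'$ of $z$ in the block lattice. Hence the cores of neighboring good sites intersect. As usual, a $*$ will indicate that diagonal steps are allowed.

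Fix a small absolute constant $\rho>0$, for which the Peierls estimates below converge. We also require the following property of independent site percolation at density $1-\rho$, which is Theorem 1.1 of \cite{DP}: outside an event of probability $Ce^{-cs^2}$, a cube of side $s$ contains a cluster with at least $99\%$ of its sites.

The range of dependence of the good sites is bounded in block units. By \cite{LSS} and Proposition \ref{fsc}, we can therefore fix $R$ and $\delta$ so that {\it under Eq.(\ref{hyp}), the good sites for $n=Rm$ dominate independent site percolation of density $1-\rho$}. We also arrange that $\delta\le\frac12$ and $\pi(m|Rm)\le\frac14$ for all $m$, so that $L(p_c)=\infty$. These are the constants in Eq.(\ref{L}).

The domination holds for $n=L(p)$. Since the good sites then percolate, there is a constant $C_0$ such that
\begin{equation}
\label{larger}
\PP_p(S_m\ncon\infty)\le\delta/2\qquad\text{for all }m\ge C_0L(p).
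\end{equation}
It follows that the domination also holds for $n=Rm$ whenever $m\ge C_0L(p)$. In the opposite direction, the minimality of $m(p)$ supplies vacant surfaces.

\begin{lemma}
\label{block}
For $p\in[p_c,\frac12]$ and $k\ge1$,
$$
\PP_p(S_k\ncon\partial S_{2k})\ge\exp\big[-C\big(1+k^2/L(p)^2\big)\big].
$$
\end{lemma}

\begin{proof}
Let $j=\lfloor\min\{k,L(p)\}/(2R)\rfloor$, so that $j<m(p)$ and $Rj\le k/2$. If $j\ge1$, cover $\partial S_k$ by $C(k/j)^2$ boxes $S_j(u)$ with $u\in\partial S_k$. The events $S_j(u)\ncon\partial S_{Rj}(u)$ each have probability more than $\delta$, and together they forbid a crossing. The bound follows by FKG. If $j=0$, we make all the bonds leaving $S_k$ vacant. This has probability at least $e^{-Ck^2}$, which suffices because $\min\{k,L(p)\}<2R$.
\end{proof}

\noindent{\it Proof of Theorem \ref{uniform}}.~
By Eq.(\ref{equiv}) we may replace $\xi(p)$ by $L=L(p)$. Blocks are taken with $n=L$.

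(i) We first bound $\PP_p(W_N)$ from below. Consider a bond which pierces the flat square spanned by $\Gamma_N$. Let $x$ be its lower endpoint and $d$ the distance from $x$ to $\Gamma_N$. If $d<8$, we require the bond to be vacant; there are at most $CN$ such bonds. Otherwise, let $k$ be the largest power of $2$ not exceeding $\min\{L,d/8\}$, let $u$ be a point of $k\ZZ^2\times\{0\}$ nearest to $x$, and require $S_k(u)\ncon\partial S_{2k}(u)$. Under these requirements, an occupied circuit which pierces the square is confined to a solid box disjoint from $\Gamma_N$. So $W_N$ occurs.

A value $k\le L/2$ arises only for $d<16k$, and so accounts for at most $CN/k$ distinct requirements. The remaining value of $k$ accounts for at most $CN^2/L^2$. Each requirement has probability at least $c$, by Lemma \ref{block}. Hence FKG gives $\PP_p(W_N)\ge\exp[-C(N+N^2/L^2)]$.

For the upper bound, one side of $\Gamma_N$ is encircled by $N$ disjoint circuits of four bonds, so $\PP_p(W_N)\le(1-p_c^4)^N$. It remains to prove $\PP_p(W_N)\le e^{-cN^2/L^2}$ when $N/L$ exceeds a large constant. Choose $cN/L$ planes of the block lattice of the form $\{x_2=t\}$, with $t\in[N/3,2N/3]$ and spacing more than $40L$. In each of them, consider the annulus of radii $30L$ and $N/2$ around the point $(\frac12,t,\frac12)$ of $\Gamma_N$.

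Suppose that a circuit of good sites goes around one of these annuli. The solid boxes of radius $20L$ about its sites avoid $\Gamma_N$. Following the cores, we obtain an occupied closed walk which is homotopic to the circuit in the complement of $\Gamma_N$, and so has linking number $\pm1$. On $W_N$, therefore, every annulus is crossed by a $*$--path of bad sites. These events are independent, and each has probability at most $e^{-cN/L}$ by a Peierls estimate. This proves (i).

(ii) Cover a horizontal section of the cube by $C(N/L)^2$ boxes $S_L(u)$. Each path counted by $F_N$ crosses one of the annuli $A_u(L,2L)$. By Lemma \ref{block} and the BK inequality, the maximal number of bond--disjoint occupied crossings of such an annulus has bounded mean. Thus $\EE_p(F_N)\le CN^2/L^2$.

Conversely, the block sites in $[N/3,2N/3]^2\times[-L,N+L]$ form at least $cN/L$ parallel vertical rectangles. In each rectangle, with probability at least $\frac12$, every $*$--path between the two vertical sides has at least $cN/L$ good sites; this is again a Peierls estimate. By Menger's theorem, the rectangle then contains $cN/L$ disjoint good paths from bottom to top. The cores along a good path contain an occupied crossing of the cube. A bond lies in $S_{20L}(z)$ for a bounded number of block sites $z$, so it is used by a bounded number of these crossings. By the max--flow min--cut theorem, $F_N$ is at least $c$ times their number, and $\EE_p(F_N)\ge cN^2/L^2$.

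(iii) The good sites of a plane percolate, so $\ell(p)\le40L+1$. Now let $k\le L$, and let $q$ be the probability that $[-L,L]^2\times\{1,\dots,k\}$ is connected to $\{\max(|x_1|,|x_2|)=2L\}$ within the slab of thickness $k$. At least $L/k$ disjoint translates of the slab fit in $\{|x_3|\le L\}$. Hence
$$
(1-q)^{L/k}\ge\PP_p(S_L\ncon\partial S_{2L})\ge c,
$$
and $q\le Ck/L$. The translates of this event by $L\ZZ^2$ have a bounded range of dependence, and an infinite cluster in the slab would produce an infinite $*$--path of them. That is impossible if $k/L$ is below a small constant. Thus $\ell(p)\ge cL$.
\qed

\medskip

Two more lemmas prepare the inhomogeneous model. The first needs no symmetry or monotonicity of the densities.

\begin{lemma}
\label{unique}
Independent percolation on $\ZZ^3$ with all densities at least $p_c$ has a.s.~at most one infinite cluster.
\end{lemma}

\begin{proof}
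Let $x,y\in S_m$, and let $\mathcal F_m$ be generated by the bonds of $S_m$. Conditionally on $\mathcal F_m$, apply Lemma \ref{glue}(iii) in $S_n$ to $A(m+1,n)$, with $X=\{x\}$, $T=\{y\}$ and $X'=T'=\partial S_n$. Letting $n\to\infty$,
$$
\PP(x\con\infty,\ x\ncon y\mid\mathcal F_m)\le\PP(y\ncon\infty\mid\mathcal F_m)^{1/3}.
$$
As $m\to\infty$, both conditional probabilities converge a.s.~to the corresponding indicators. So a.s.~$x\con\infty$ and $x\ncon y$ imply $y\ncon\infty$.
\end{proof}

\begin{lemma}
\label{escape}
For any profile, any site $z$ and any $j\ge0$,
$$
\tilde\PP\big(S_{2^j}(z)\ncon\infty\big)\le C\sum_{k\ge j}\exp\Big[-c\,\frac{4^k}{L(p_k)^2}\Big],\qquad p_k=p(\|z\|+2^k).
$$
\end{lemma}

\begin{proof}
Couple all densities by uniform variables on the bonds, so that every $p_k$--occupied bond of $S_{2^k}(z)$ is occupied. Let $n_k$ be the smallest number $R2^i$ with $2^i\ge C_0L(p_k)$. This sequence is nondecreasing and $n_k\asymp L(p_k)$. We may assume that $2^k\ge1000\,n_k$ for all $k\ge j$, since otherwise the bound holds with $C$ large.

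Consider the list of pairs
$$
(j,n_j),\ (j,2n_j),\ \dots,\ (j,n_{j+1}),\ (j+1,n_{j+1}),\ \dots,\ (j+1,n_{j+2}),\ \dots
$$
in which each step either doubles the second entry or adds one to the first. To the pair $(k,n)$ we associate the array of sites of $z+\frac n2\ZZ^3$ in $S_{2^{k-1}}(z)$, with goodness defined at density $p_k$. The cores lie in $S_{2^k}(z)$, so they are occupied. Let $H(k,n)$ be the event that a connected set of good sites contains $99\%$ of the array. By Eq.(\ref{larger}) and the choice of $\rho$, it fails with probability at most $C\exp[-c4^k/n^2]$. For fixed $k$, the sum of these bounds is of the order of its last term, where $n=n_{k+1}$. The sum over the whole list is therefore at most the right side of the lemma.

Suppose that all the events $H(k,n)$ occur, and let $(k',n')$ follow $(k,n)$ in the list. One of the two arrays contains the other and has at most ten times as many sites. So the two large good sets share a site $u$. The core of $u$ for $(k',n')$ contains a path from $S_{n'/2}(u)$ to $\partial S_{4n'}(u)$. This path is $p_k$--occupied and crosses $A_u(n,3n)$, so it meets the core of $u$ for $(k,n)$. The cores of all the large good sets thus lie in one infinite cluster, which meets $S_{2^j}(z)$.
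\end{proof}

\noindent{\it Proof of Theorem \ref{main}}.~
Here constants may depend on the profile. Part (i) follows from Lemma \ref{escape}, with $z=0$ and $j\to\infty$, and from Lemma \ref{unique}.

For (ii) we follow \cite{CN} in replacing connections to infinity by local events. Fix $w<w'<u<1$. For a site $z$ of large norm $r$, put
$$
l=l(z)=\lfloor r^u\rfloor,\qquad E_z=\{z\con\partial S_l(z)\},
$$
and let $m$ be the power of $2$ in $[r^{w'},2r^{w'})$. For $2^k\ge m$ we have $L(p(r+2^k))\le C2^{kw/w'}$. So Lemma \ref{escape} gives $\tilde\PP(S_m(z)\ncon\infty)\le Ce^{-r^c}$. Apply Lemma \ref{glue}(iii) to $A_z(m,l)$, with $X=\{z\}$, $X'=\partial S_l(z)$, $T=\partial S_n(z)$ and $T'=S_m(z)$. Letting $n\to\infty$,
\begin{equation}
\label{local}
\tilde\PP(E_z,\ z\ncon\infty)\le Cr^{-c}\,\tilde\PP(E_z).
\end{equation}
The same argument for a constant profile shows that
\begin{equation}
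\label{localhom}
\pi_q(l)\le(1+Cr^{-c})P_\infty(q)\qquad\text{for all }q\in[p(r),\tfrac12].
\end{equation}
Let $f(r)=P_\infty(p(r))$, a nonincreasing function. Comparing with the extreme densities in $S_l(z)$, we obtain
\begin{equation}
\label{sandwich}
f(r+l)\le\tilde\PP(E_z)\le(1+Cr^{-c})f(r-l).
\end{equation}

Eqs.(\ref{localhom}) and (\ref{qm}) also give $f(r)\ge c/r$ for large $r$, so $I_N\ge cN^2$. We claim that, for $t\in[\frac12,2]$,
\begin{equation}
\label{dilate}
\sum_{z\in S_N}f(t\|z\|)=\big(1+O(|t-1|+N^{-1/2})\big)I_N .
\end{equation}
Indeed, let $J(s)=\int_{\|x\|\le s}f(\|x\|)\,dx$. The sites of $S_{\sqrt N}$ contribute $O(N^{3/2})$ to the sum. For the other sites, moving within a unit cube changes the norm by a factor $1+O(N^{-1/2})$. Up to $O(N^{3/2})$, the sum thus lies between two numbers of the form $t_*^{-3}J(t_*(N+\frac12))$ with $t_*=t+O(N^{-1/2})$. Since $J(s)$ is nondecreasing and $J(s)/s^3$ is nonincreasing, these numbers are $(1+O(|t-1|+N^{-1/2}))J(N)$. Comparison with the case $t=1$ proves the claim.

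Let $\Psi_N'=\sum\mathbb I_{E_z}$, summed over $z\in S_N\setminus S_{\sqrt N}$. For these sites $l/r\le N^{-(1-u)/2}$. By Eqs.(\ref{local}), (\ref{sandwich}) and (\ref{dilate}),
\begin{equation}
\label{mean}
\tilde\EE\Psi_N'=(1+O(N^{-c}))I_N,\qquad\tilde\EE|\Psi_N-\Psi_N'|\le CN^{-c}I_N .
\end{equation}

For the variance, fix $x\in S_N\setminus S_{\sqrt N}$ with $N$ large, and put $l=l(x)$ and $q=p(\|x\|/2)$. If $E_y$ is not independent of $E_x$, then $\|x-y\|\le3l$ and $l(y)\ge l/2$. In that case $\tilde\PP(E_x\cap E_y)\le\pi_q(\|x-y\|/6)^2$. By Eqs.(\ref{sum}) and (\ref{localhom}),
$$
\sum_y\mathrm{Cov}(\mathbb I_{E_x},\mathbb I_{E_y})\le Cl^3f(\|x\|/2)^2\le CN^{-c}I_N\,f(\|x\|/2),
$$
where the last step uses $\|x\|^3f(\|x\|/2)\le CI_N$. Summing over $x$ with Eq.(\ref{dilate}), we find that $\Psi_N'$ has variance at most $CN^{-c}I_N^2$. Together with Eq.(\ref{mean}), this proves Eq.(\ref{L1}).

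Finally, fix $\varepsilon>0$ and let $N_i=\lfloor(1+\varepsilon)^i\rfloor$. By Eq.(\ref{L1}) and the Borel--Cantelli lemma, $\Psi_{N_i}/I_{N_i}\to1$ a.s. Both $\Psi_N$ and $I_N$ are nondecreasing, and $I_{N_{i+1}}/I_{N_i}\le|S_{N_{i+1}}|/|S_{N_i}|\to(1+\varepsilon)^3$. Letting $\varepsilon\to0$ gives the strong law.
\qed

\section{A Sharp Transition}

For a general profile, let $K(r)=r/\xi(p(r))$ be the distance to the origin in units of the local correlation length. To prescribe $K$ we use the generalized inverse
$$
\alpha(t)=\inf\big(\{p\in(p_c,\tfrac12]:\ \xi(p)\le t\}\cup\{\tfrac12\}\big).
$$
The appendix shows that $\alpha(t)>p_c$, and that $\xi(\alpha(t))\asymp t$ for large $t$. The marginal profiles are
\begin{equation}
\label{loglog}
p(r)=\alpha\Big(\frac r{\kappa\sqrt{\log\log r}}\Big)\qquad(r\ge16),
\end{equation}
with $\kappa>0$, and with $p(r)=\frac12$ for $r<16$.

\begin{theorem}
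\label{final}
There are constants $0<c_*<C_*<\infty$ such that the following hold for every profile.
\begin{enumerate}[(i)]
\item If $\sum_k\exp[-c_*K(2^k)^2]<\infty$, there is a.s.~exactly one infinite cluster.
\item If $\sum_k\exp[-C_*K(2^k)^2]=\infty$, all clusters are a.s.~finite.
\end{enumerate}
In particular, the profiles of Eq.(\ref{loglog}) have a threshold $\kappa_c\in(0,\infty)$: the first conclusion holds for $\kappa>\kappa_c$ and the second for $\kappa<\kappa_c$.
\end{theorem}

\begin{proof}
For (i), Lemma \ref{escape} and Eq.(\ref{equiv}) bound $\tilde\PP(S_{2^j}\ncon\infty)$ by a multiple of the tail of the series, provided that $c_*$ is small. This tail tends to zero. Uniqueness is Lemma \ref{unique}.

For (ii), the event $S_{2^k}\ncon\partial S_{2^{k+1}}$ depends only on the bonds $\{x,y\}$ with $2^k<\max\{\|x\|,\|y\|\}\le2^{k+1}$. These events are thus independent, and the relevant densities are at most $p(2^k)$. By Lemma \ref{block}, their probabilities are at least $c\exp[-C_*K(2^k)^2]$ when $C_*$ is large. Almost surely, infinitely many of them occur, and then no cluster is infinite.

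For Eq.(\ref{loglog}) we have $K(2^k)^2\asymp\kappa^2\log k$ for large $k$, with constants independent of $\kappa$. So (i) applies when $\kappa$ is large and (ii) when $\kappa$ is small. The densities increase with $\kappa$, and the existence of an infinite cluster is a tail event. This gives the threshold.
\end{proof}

\noindent{\it Proof of Corollary \ref{cor}}.~
If $\lambda\nu<1$, Theorem \ref{main} applies with any $w\in(\lambda\nu,1)$. If moreover $\beta$ exists, then $P_\infty(p(r))=r^{-\beta\lambda+o(1)}$. We saw that this function is at least $c/r$, so $\beta\lambda\le1$ and $I_N=N^{3-\beta\lambda+o(1)}$.

If $\lambda\nu>1$, there are arbitrarily large $r$ with $\xi(p(r))\ge r$. Since $\xi$ is comparable to the monotone function $L$, we have $K(2^k)\le C$ whenever $r\le2^k<2r$ for such an $r$. The series in Theorem \ref{final}(ii) therefore diverges.
\qed

\section{Appendix}

It remains to prove the facts about $\xi$, $\nu$ and $\alpha$ quoted above. The arguments use only Lemma \ref{block} and the coarse graining which precedes it.

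\medskip

\noindent\textit{Proof that} $\xi(p)\asymp L(p)$.~~~
Take blocks with $n=L=L(p)$, and let $k\ge10L$. Suppose that the cluster $\mathcal C$ of the origin is finite and reaches $\partial S_k$. Let $\mathcal X$ be the set of block sites $z$ for which $\mathcal C$ meets $S_L(z)$. It is finite and connected, and it contains the origin. If $z\in\mathcal X$ is good, then $\mathcal C$ crosses $A_z(L,3L)$ and so contains the core of $z$. This core meets $S_{L/2}(z)$, so all the neighbors of $z$ are in $\mathcal X$.

The sites of $\mathcal X$ adjacent to the infinite component of its complement are therefore bad. They form a $*$--connected set (\cite{DP}, Lemma 2.1) with the same bounding box as $\mathcal X$. This set has some size $s\ge ck/L$ and lies within $s$ block spacings of the origin. Hence
$$
\PP_p(0\con\partial S_k,\ 0\ncon\infty)\le\sum_{s\ge ck/L}(2s+1)^3(C\rho)^s\le Ce^{-ck/L},
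$$
which gives $\xi\le CL$.

Conversely, let $j=\lceil2k/L\rceil+2$, and consider the segment from the origin to $(jL/2,0,0)$. Its block sites are all good with probability at least $(1-\rho)^{j+1}$. This event depends only on the $20L$--neighborhood of the segment. Cover the boundary of the $23L$--neighborhood by $Cj$ boxes $S_L(u)$ centered on it, and require $S_L(u)\ncon\partial S_{2L}(u)$ for each of them. This is independent of the first event, and it has probability at least $e^{-Cj}$ by Lemma \ref{block} and FKG. When both events occur, some site of $S_{L/2}$ has a finite cluster which reaches distance $k$ from it. By translation invariance,
$$
|S_{L/2}|\ \PP_p(0\con\partial S_k,\ 0\ncon\infty)\ge e^{-Ck/L},
$$
and so $\xi\ge cL$.
\qed

\medskip

\noindent\textit{Proof that} $0<\nu<\infty$.~~~
Let $g_m(q)=\PP_q(S_m\con\partial S_{Rm})$, so that $c\le g_m(p_c)\le\frac14$. For $m=m(p)$ we have $g_m(p)\ge\frac12$, while $g_m'\le Cm^3$ by Russo's formula. Thus $L(p)\ge c(p-p_c)^{-1/3}$.

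For the other bound, take $p$ near $p_c$ and $m=m(p)-1$. Then $c\le g_m\le1-\delta$ on $[p_c,p]$. Lemma \ref{block}, applied to dyadic annuli, gives $\pi_p(j)\le Cj^{-c}$ for $1\le j\le L(p)$. As in \cite{DRT}, we decide whether $S_m\con\partial S_{Rm}$ by exploring the clusters of $\partial S_k$ in $S_{Rm}$, with $k$ uniform in $[m,Rm]$. At any density $q\le p$, a given bond is examined with probability at most $Cm^{-1}\sum_{j\le Rm}\pi_p(j)\le Cm^{-c}$. The inequality of \cite{OSSS} bounds $g_m(1-g_m)$ by a constant times this quantity times $g_m'$. Hence $g_m'\ge cm^c$ on $[p_c,p]$, and $p-p_c\le CL(p)^{-c}$.
\qed

\medskip

\noindent\textit{Proof that} $\xi(\alpha(t))\asymp t$.~~~
Since $\xi$ diverges at $p_c$, the number $q=\alpha(t)$ exceeds $p_c$. For large $t$ it is less than $\frac12$. The finitely many strict inequalities which express the minimality of $m(q)$ persist slightly above $q$, so $L$ is constant on some interval $[q,q+\varepsilon)$. This interval contains a point where $\xi\le t$, and hence $L(q)\le Ct$.

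On the other hand, Eq.(\ref{larger}) and continuity show that $m(p)\le\lceil C_0L(q)\rceil$ for $p$ slightly below $q$. For such $p$ we have $t<\xi(p)\le CL(q)$. Thus $\xi(q)\asymp L(q)\asymp t$.
\qed

\end{document}
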